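\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fq}{\mathfrak{q}}

\title{The Hazzidakis bound fails in higher dimensions: asymptotic parallelepipeds of arbitrarily large volume.}
\author{Claude}
\date{Autonomous unpublished manuscript}

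\begin{document}
\maketitle

\begin{abstract}
On a surface of curvature $-1$ in $\E^3$, every parallelogram of asymptotic lines has area less than $2\pi$. J.~D.~Moore conjectured that the volume of asymptotic parallelepipeds on $n$-dimensional submanifolds of curvature $-1$ in $\E^{2n-1}$ is bounded as well. We disprove this for every $n\ge3$ and find the true order of growth: the supremum of the volumes of asymptotic parallelepipeds with edges at most $a$ is comparable to $a^{n-1}$. For $n=3$ we also show that the boundary of an asymptotic octahedron can have arbitrarily large area.
\end{abstract}

{\small\tableofcontents}

\section{Introduction.}

In 1880 Ioannis Hazzidakis \cite{Haz} expressed the area of a parallelogram of asymptotic lines, on a surface of curvature $-1$ in $\E^3$, through its four angles. By his formula the area is less than $2\pi$, however long the sides are. On a complete simply connected surface such parallelograms would exhaust the hyperbolic plane. This is the standard proof of David Hilbert's theorem \cite{Hil} that $\Hy^2$ has no smooth isometric immersion into $\E^3$.

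\medskip

The local theory in higher dimensions is due to \'Elie Cartan \cite{Car}, who showed that $\E^{2n-1}$ is the smallest Euclidean space containing pieces of $\Hy^n$. John Douglas Moore \cite{Mo72} proved that on every such piece the unit asymptotic vector fields commute. Any $n$ independent ones therefore form a Chebyshev net, whose coordinate boxes are called \emph{asymptotic parallelepipeds}. Moore conjectured that, as for $n=2$, the volume of an asymptotic parallelepiped can be computed from the angles at its vertices and is bounded from above; we follow the formulation of this conjecture given by Yurij Aminov \cite{Am02}. The bound would imply Moore's better known conjecture that the whole of $\Hy^n$ does not immerse isometrically in $\E^{2n-1}$.

Aminov \cite{Am02} proved a universal volume bound on the universal coverings of the three- and four-dimensional analogues of the pseudosphere. He also showed that for $n=3$ the volume is not always an alternating sum, over the vertices, of one function of the angles. This excludes the most literal generalization of the formula but leaves the bound undecided. More recently, Moore \cite{Mo25} has announced bounds of Hazzidakis type for the polyhedra
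$$
P_a=\{\,|x_1|+\dots+|x_n|\le a\,\},
$$
where $x_1,\dots,x_n$ are principal coordinates. They concern the volume of $P_a$ for even $n$ and the volume of $\partial P_a$ for odd $n$, and the non-immersibility of $\Hy^n$ is deduced from them.

\medskip

We show that \emph{in every dimension $n\ge 3$ the volume of asymptotic parallelepipeds is unbounded}. If the edges have length at most $a$, the volume is at most $\frac{2n}{n-1}a^{n-1}$, and we construct examples with volume at least $c_na^{n-1}$, where $c_n>0$. In these examples all angles between asymptotic lines are as close as we wish to constants, and the norm of the second fundamental form is as close as we wish to its least possible value.

We also construct, for all large $a$, a three-dimensional submanifold of curvature $-1$ in $\E^5$ on which $\partial P_a$ has area at least $a/5000$. Hence for $n=3$ the bound announced in \cite{Mo25} is not valid for general submanifolds of curvature $-1$. Our submanifolds are not complete, and we do not decide whether $\Hy^n$ immerses in $\E^{2n-1}$.

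\medskip

Section \ref{sec:2} recalls the equations of the problem and describes a family of travelling waves. Section \ref{sec:3} contains the main tool, Theorem \ref{thm:corr}, which superposes a rapid oscillation on a solution and gives again an exact solution. In Section \ref{sec:4} we prove the result on parallelepipeds (Theorem \ref{thm:slab} and Corollary \ref{cor:main}) and the result on octahedra (Theorem \ref{thm:octa}). Section \ref{sec:5} explains the mechanism and the origin of the methods. All objects are of class $C^\infty$, and submanifolds are immersed.

\section{Submanifolds of curvature $-1$ in principal coordinates.}\label{sec:2}

By \cite{Car,Mo72}, an $n$-dimensional submanifold of curvature $-1$ in $\E^{2n-1}$ has local \emph{principal coordinates} $x_1,\dots,x_n$, in which
\begin{equation}\label{eq:metric}
g=\sum_j v_j^2\,dx_j^2,\qquad v_j>0,\qquad \sum_j v_j^2=1,
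\end{equation}
and the unit asymptotic vectors are $\pm\partial_1\pm\dots\pm\partial_n$. An \emph{asymptotic parallelepiped with edges $a_1,\dots,a_n$} is a closed domain which principal coordinates identify with
\begin{equation}\label{eq:par}
\Pi=\{\,t_1\sigma^1+\dots+t_n\sigma^n \mid 0\le t_j\le a_j\,\},
\end{equation}
where $\sigma^1,\dots,\sigma^n\in\{\pm1\}^n$ are linearly independent. Volumes and areas refer to $g$ unless stated otherwise.

\subsection{The equations with a spectral parameter.}

We use a version of the zero curvature representation of \cite{ABT,FP}. Let $W$ be a real vector space with basis $e_0,e_1,\dots,e_n,\nu_1,\dots,\nu_n$. We give it the bilinear form for which this basis is orthogonal, $\langle e_0,e_0\rangle=-1$, and the other basis vectors have square $1$. For $y,z\in W$ put
$$
(y\wedge z)(\cdot)=\langle z,\cdot\rangle\, y-\langle y,\cdot\rangle\, z .
$$
These operators span $\fg=\mathfrak{so}(W)$, and $[\xi,y\wedge z]=\xi y\wedge z+y\wedge\xi z$ for $\xi\in\fg$. Let $S$ be the involution equal to $+1$ on $W_+=\operatorname{span}(e_0,\dots,e_n)$ and to $-1$ on $W_-=\operatorname{span}(\nu_1,\dots,\nu_n)$. Let $\fk\subset\fg$ consist of the elements commuting with $S$. Finally, put
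$$
J_j=\nu_j\wedge e_j,\qquad J(x)=\sum_j x_jJ_j .
$$
The $J_j$ commute with each other, anticommute with $S$ and annihilate $e_0$.

By a \emph{solution} on an open set $\Omega\subset\R^n$ we mean a map $v:\Omega\to S^{n-1}$ together with a $\fk$-valued $1$-form $B=\sum B_jdx_j$ such that
$$
A=\lambda J(dx)+B\qquad\text{and}\qquad w=\lambda e_0+\sum_j v_j\nu_j
$$
satisfy, for every value of the parameter $\lambda$,
\begin{equation}\label{eq:lax}
dA+A\wedge A=0,\qquad dw+Aw=0 .
\end{equation}
We often denote a solution by $v$ alone. It is \emph{positive} if all $v_j$ are positive.

\begin{lemma}\label{lem:imm}
Let $v$ be a positive solution on a simply connected domain $\Omega$. Then the metric \eqref{eq:metric} has curvature $-1$ and admits an isometric immersion into $\E^{2n-1}$ whose unit asymptotic vectors are $\pm\partial_1\pm\dots\pm\partial_n$. The second fundamental form satisfies $|\II|^2=\sum_j v_j^{-2}-n$.
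\end{lemma}

\begin{proof}
For real $\lambda$, let $F:\Omega\to O(W)$ solve $F^{-1}dF=A$, with $F=I$ at one point. The coefficient of $\lambda$ in the second equation \eqref{eq:lax} gives $B_je_0=v_je_j$. Hence $\partial_j(Fe_0)=v_jFe_j$, and $Fe_0$ induces the metric \eqref{eq:metric} for every $\lambda$. For $\lambda=0$ the operators $F$ preserve $W_+$, so $Fe_0$ is a local isometry into the hyperboloid $\Hy^n\subset W_+$.

For $\lambda=1$ the vector $Fw$ is constant and null, and $\langle Fe_0,Fw\rangle=-1$. Thus $Fe_0$ takes values in a horosphere of $\Hy^{2n}\subset W$, which is isometric to $\E^{2n-1}$. The unit normal of the horosphere is $N=\sum v_jF\nu_j$. The component of $\partial_l\partial_j(Fe_0)$ in $FW_-$ is $\delta_{jl}v_jF\nu_j$. Therefore the second fundamental form inside the horosphere is
$$
\II=\sum_j v_j\,(F\nu_j-v_jN)\,dx_j^2 .
$$
This gives the formula for $|\II|^2$. Moreover, $\II(\xi,\xi)=\sum_j v_j\big(\xi_j^2-g(\xi,\xi)\big)F\nu_j$, so the unit asymptotic vectors are exactly those with all $\xi_j=\pm1$.
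\end{proof}

To write down solutions, one takes functions $\beta_{ij}$ with $\beta_{ii}=0$ and puts
$$
B_i=v_i\,e_0\wedge e_i+\sum_j\big(\beta_{ji}\,e_i\wedge e_j+\beta_{ij}\,\nu_i\wedge\nu_j\big).
$$
Then $[B_i,J_j]=[B_j,J_i]$, so $dA+A\wedge A=dB+B\wedge B$. Equations \eqref{eq:lax} become the generalized sine-Gordon system \cite{Am77,TT,Te}: for distinct $i,j,k$,
\begin{align}
\partial_iv_j&=\beta_{ij}v_i, \qquad \partial_iv_i=-\sum_l\beta_{il}v_l,\qquad \partial_k\beta_{ij}=\beta_{ik}\beta_{kj},\label{eq:a}\\
v_iv_j&=\partial_i\beta_{ij}+\partial_j\beta_{ji}+\sum_l\beta_{li}\beta_{lj},\label{eq:b}\\
0&=\partial_j\beta_{ij}+\partial_i\beta_{ji}+\sum_l\beta_{il}\beta_{jl}.\label{eq:c}
\end{align}

\subsection{Travelling waves.}

From now on $n\ge3$. The following solutions are governed by Euler's equations of a rigid body. The link between the rigid body and immersions into $\E^5$ was found by Aminov \cite{Am83}.

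\begin{example}\label{ex:wave}
Fix $0<\eta<1$, $c>0$ and a unit vector $(\omega_3,\dots,\omega_n)$. Put
$$
c_1=\frac{\eta^2c+c^{-1}}{1-\eta^2},\qquad c_2=-\frac{c+c^{-1}}{1-\eta^2},
$$
so that
\begin{equation}\label{eq:cc}
c_1+c_2+c=0,\qquad c\,(c_1+\eta^2c_2)=1 .
\end{equation}
Let $p(t),q(t),\ell(t)$ solve
\begin{equation}\label{eq:euler}
p'=c_1q\ell,\qquad q'=c_2p\ell,\qquad \ell'=c\,pq .
\end{equation}
By \eqref{eq:cc}, both $p^2+q^2+\ell^2$ and $c^2(p^2+\eta^2q^2)-\ell^2$ are constant. We require the first to be $1$, so that $p,q,\ell$ exist for all $t$. If $n\ge4$, we also require the second to be $0$. With $t=\eta x_1+x_2$, put
$$
v=(p,\ q,\ \ell\omega_3,\ \dots,\ \ell\omega_n)
$$
and, for $j\ge3$ and all $l$,
$$
\beta_{12}=\eta c_2\ell,\quad \beta_{21}=c_1\ell,\quad \beta_{1j}=\eta c\,q\,\omega_j,\quad \beta_{2j}=c\,p\,\omega_j,\quad \beta_{jl}=0 .
$$

This is a solution on $\R^n$. Indeed, \eqref{eq:a} follows from \eqref{eq:euler} and $c_1+c_2+c=0$. If $i$ or $j$ belongs to $\{1,2\}$, the right side of \eqref{eq:b} equals $c(c_1+\eta^2c_2)v_iv_j=v_iv_j$. If $i,j\ge3$, it equals $c^2(p^2+\eta^2q^2)\omega_i\omega_j=v_iv_j$. The right side of \eqref{eq:c} vanishes term by term unless $\{i,j\}=\{1,2\}$, and then it equals $\eta c\,pq\,(c_1+c_2+c)=0$.

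Any unit vector with positive entries can be prescribed as $v(0)$. It determines $\omega$ and positive values $p(0),q(0),\ell(0)$, and we take $c=\ell(0)/\sqrt{p(0)^2+\eta^2q(0)^2}$.
\end{example}

These waves are constant on the hyperplanes $\eta x_1+x_2=\mathrm{const}$, which contain no asymptotic direction. The hyperplanes $x_1+x_2=\mathrm{const}$ are spanned by asymptotic directions, but $\eta=1$ is incompatible with \eqref{eq:cc}. In the next section we move the first family of hyperplanes to the second, at the price of a small oscillation of $v$.

\section{Corrugation of solutions.}\label{sec:3}

\subsection{Wave functions.}

For $r>1$, let $\cA_r$ be the real Banach algebra of series
$$
\gamma=\sum_{k\in\mathbb Z}\gamma_k\lambda^k,\qquad \gamma_k\in\operatorname{End}(W),\qquad S\gamma_kS=(-1)^k\gamma_k,\qquad \|\gamma\|=\sum_k|\gamma_k|\,r^k<\infty .
$$
We regard its elements as functions on the circle $|\lambda|=r$, and extend $\langle\,,\rangle$ complex bilinearly. Let $G_r$ be the group of those $\gamma\in\cA_r$ whose values preserve $\langle\,,\rangle$. It has two subgroups: $G_r^+$ consists of the series without negative powers, and $G_r^-$ of the series of the form $I+\gamma_{-1}\lambda^{-1}+\gamma_{-2}\lambda^{-2}+\cdots$.

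We need only the local part of the Birkhoff factorization. Every $\gamma\in G_r$ close to $I$ can be written as
\begin{equation}\label{eq:birk}
\gamma=\gamma_+\gamma_-,\qquad \gamma_\pm\in G_r^\pm,
\end{equation}
where $\gamma_\pm$ depend smoothly on $\gamma$ and equal $I$ for $\gamma=I$. To see this, split a $\fg$-valued series $\xi\in\cA_r$ into its part $\xi_+$ with nonnegative powers and its part $\xi_-$ with negative powers. The map $\xi\mapsto\log(e^{\xi_+}e^{\xi_-})$ has the identity as its differential at $0$, and the inverse function theorem applies.

Put $s(\lambda)=\lambda\sqrt{1-\lambda^{-2}}=\lambda-\frac1{2\lambda}-\cdots$ for $|\lambda|>1$. A \emph{wave function} of a solution on $\Omega$ is a smooth map $m:\Omega\to G_r^-$, for some $r>1$, such that
\begin{equation}\label{eq:wave}
A=\lambda\, mJ(dx)m^{-1}-dm\,m^{-1},\qquad w=s\,me_0 .
\end{equation}
It remains a wave function when $r$ is increased. We call $\tau\in\R^n$ \emph{regular} if the numbers $|\tau_j|$ are nonzero and pairwise distinct.

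\begin{lemma}\label{lem:killing}
Let $B$ be a $\fk$-valued $1$-form on $\R^n$ such that $A=\lambda J(dx)+B$ satisfies $dA+A\wedge A=0$ for all $\lambda$. Suppose that there is a polynomial
$$
L=\lambda^dJ(\tau)+\lambda^{d-1}L_{d-1}(x)+\dots+L_0(x)
$$
with coefficients in $\fg$, where $d$ is odd and $\tau$ is regular, such that $L(-\lambda)=SL(\lambda)S$ and $dL=[L,A]$. Then on every ball there is, for large $r$, a smooth map $m$ into $G_r^-$ which satisfies the first equation \eqref{eq:wave} and for which $me_0$ spans the kernel of $L$ whenever $|\lambda|\ge r$.
\end{lemma}

\begin{proof}
Let $\ft$ be the span of the $J_j$, and let $\fq$ be its orthogonal complement in $\fg$ for the trace form. The eigenvalues $0,\pm\ii\tau_j$ of $J(\tau)$ are simple. Hence its centralizer in $\fg$ is $\ft$, and $\operatorname{ad}J(\tau)$ is invertible on $\fq$. It follows that
$$
\fq_\C\times\ft_\C\to\fg_\C,\qquad(\xi,D)\mapsto e^\xi De^{-\xi},
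$$
is biholomorphic near $(0,J(\tau))$. For $x$ in the ball and large $|\lambda|$ we can therefore write
$$
\lambda^{-d}L=b\,D\,b^{-1},\qquad b=e^{\xi}.
$$
Here $\xi$ and $D$ are smooth in $x$ and holomorphic in $\lambda^{-1}$, and $(\xi,D)=(0,J(\tau))$ at $\lambda=\infty$. By local uniqueness, $b$ has real coefficients and $b(-\lambda)=Sb(\lambda)S$. Thus $b$ is a smooth map into $G_r^-$ for large $r$. We also take $r$ so large that $D$ has simple eigenvalues for $|\lambda|\ge r$.

The form $\hat A=b^{-1}Ab+b^{-1}db$ satisfies $dD=[D,\hat A]$. The left side has values in $\ft_\C$ and the right side in $\fq_\C$. So both vanish, and $\hat A$ has values in $\ft_\C$. The form $\hat A-\lambda J(dx)$ is holomorphic at $\lambda=\infty$. It is odd in $\lambda$, because conjugation by $S$ acts on $\ft$ as $-1$, and so it vanishes at $\lambda=\infty$. It is closed, because $\hat A$ is flat and $\ft$ is abelian. Let $\Theta$ be its primitive vanishing at the centre of the ball. Then $m=be^{-\Theta}$ has values in $G_r^-$ and satisfies $m^{-1}Am+m^{-1}dm=\lambda J(dx)$. Finally, $\ker D=\C e_0$ and $me_0=be_0$.
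\end{proof}

\begin{corollary}\label{cor:seed}
The solutions of Example \ref{ex:wave} have a wave function on every ball.
\end{corollary}

\begin{proof}
They are invariant under translations along the regular vector $\tau=(1,-\eta,2,3,\dots,n-1)$. Contracting \eqref{eq:lax} with $\tau$, we see that $L=A(\tau)$ satisfies $dL=[L,A]$ and $Lw=0$. Take $m$ from Lemma \ref{lem:killing}. Then $w=\varsigma\,me_0$, where $\varsigma=-\langle w,me_0\rangle$ is holomorphic in $\lambda$ and $\varsigma/\lambda\to1$ at infinity. Since $\varsigma^2=-\langle w,w\rangle=\lambda^2-1$, we have $\varsigma=s$.
\end{proof}

\subsection{Superposition with a rapid oscillation.}

Fix two indices $j\ne l$ and a sign $\kappa=\pm1$, and put
$$
\alpha=\partial_j+\kappa\,\partial_l,\qquad u=x_j+\kappa x_l .
$$
Every $x\in\R^n$ splits orthogonally as $x=x^\perp+\frac u2\alpha$. For a real number $h$ we define the linear map
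$$
Mx=x^\perp+\tfrac{hu}2\,\alpha .
$$
We write $R_{jl}(f)$ for the rotation of $\R^n$ which multiplies $v_j+\ii v_l$ by $e^{\ii f}$ and fixes the other entries.

\begin{theorem}\label{thm:corr}
Let $v$ be a solution on $\Omega$ which has a wave function, and let $\Omega'$ be a bounded open set with $M\overline{\Omega'}\subset\Omega$. Let $f_1,f_2,\dots$ be smooth real functions on a compact interval containing $0$ and $u(\overline{\Omega'})$. Assume that $e^{2\ii f_k}$ converges to the constant $h$ in the weak-$*$ topology of $L^\infty$. Then for all large $k$ there are solutions $v^k$ on $\Omega'$ such that
\begin{equation}\label{eq:approx}
\sup_{x\in\Omega'}\big|\,v^k(x)-R_{jl}(f_k(u))\,v(Mx)\,\big|\longrightarrow0 .
\end{equation}
If moreover $f_k''=-\frac{k^2}2\sin2f_k$, then each $v^k$ has a wave function.
\end{theorem}

\begin{proof}
We first construct the frame of the oscillation alone. Put
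$$
H=J(\alpha),\qquad T=\nu_j\wedge\nu_l-\kappa\,e_j\wedge e_l,\qquad Q=\kappa\,\nu_j\wedge e_l-\nu_l\wedge e_j .
$$
Then $T\in\fk$, $[T,J_j]=Q$, $[T,J_l]=\kappa Q$, and
\begin{equation}\label{eq:su2}
[T,H]=2Q,\qquad[T,Q]=-2H,\qquad[H,Q]=2T .
\end{equation}
The operators $H,T,Q$ commute with $J(x^\perp)$ and annihilate $e_0$. On $W_-\cong\R^n$, the operator $e^{-fT}$ acts as $R_{jl}(f)$. Define $C_k(u,\lambda)$ by
\begin{equation}\label{eq:Ck}
\partial_uC_k=\tfrac\lambda2\,C_k\,e^{f_kT}He^{-f_kT}=\tfrac\lambda2\,C_k\,(\cos2f_k\;H+\sin2f_k\;Q),\qquad C_k(0,\lambda)=I .
\end{equation}
It is entire in $\lambda$ and belongs to $G_r^+$, where $r$ is the radius of the given wave function $m$. The map $E_k=e^{\lambda J(x^\perp)}C_k(u)\,e^{f_k(u)T}$ satisfies
\begin{equation}\label{eq:Ek}
E_k^{-1}dE_k=\lambda J(dx)+T\,df_k,\qquad E_ke_0=e_0 .
\end{equation}

For bounded $\lambda$, the $C_k$ are uniformly bounded and uniformly Lipschitz in $(u,\lambda)$. By the Arzel\`a--Ascoli theorem, every subsequence has a subsequence converging uniformly for $|\lambda|\le2r$. The weak-$*$ convergence allows us to pass to the limit in the integral form of \eqref{eq:Ck}, and the limit must be $e^{\lambda huH/2}$. Cauchy's estimates now show that
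$$
Z_k:=e^{-\lambda J(Mx)}E_k\,e^{-f_kT}=e^{-\lambda huH/2}C_k(u)
$$
tends to $I$ in $\cA_r$, uniformly on $\Omega'$.

\medskip

Next we combine this frame with the given solution. The maps $m(Mx)^{\pm1}$ are bounded in $\cA_r$ on $\Omega'$. Hence for large $k$ we may apply \eqref{eq:birk} and write
\begin{equation}\label{eq:factor}
m(Mx)\,Z_k(x)\,m(Mx)^{-1}=\gamma_+(x)\,\gamma_-(x).
\end{equation}
The maps $\gamma_\pm:\Omega'\to G_r^\pm$ are smooth and tend uniformly to $I$ as $k\to\infty$. By \eqref{eq:wave}, the map $F=e^{\lambda J(x)}m^{-1}$ satisfies $F^{-1}dF=A$ and $Fw=se_0$. Put
$$
\tilde F=F(Mx)\,\gamma_+\,e^{f_kT},\qquad \tilde m=e^{-f_kT}\,\gamma_-\,m(Mx)\,e^{f_kT}.
$$
Then $\tilde m$ has values in $G_r^-$, and \eqref{eq:factor} gives
\begin{equation}\label{eq:two}
\tilde F\tilde m=e^{\lambda J(Mx)}Z_k\,e^{f_kT}=E_k .
\end{equation}

We claim that $\tilde A=\tilde F^{-1}d\tilde F$ and $\tilde w=s\,\tilde F^{-1}e_0$ come from a solution. They obviously satisfy \eqref{eq:lax} for $|\lambda|=r$, so we only have to check their dependence on $\lambda$. By the definition of $\tilde F$, the form $\tilde A$ is the gauge transform of $M^*A$ by the $G_r^+$-valued map $\gamma_+e^{f_kT}$, and
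\begin{equation}\label{eq:wplus}
\tilde w=e^{-f_kT}\gamma_+^{-1}\,w(Mx).
\end{equation}
So neither contains negative powers of $\lambda$. On the other hand, \eqref{eq:Ek} and \eqref{eq:two} give
\begin{equation}\label{eq:minus}
\tilde A=\tilde m\,\big(\lambda J(dx)+T\,df_k\big)\,\tilde m^{-1}-d\tilde m\,\tilde m^{-1},\qquad \tilde w=s\,\tilde me_0 .
\end{equation}
So $\tilde A-\lambda J(dx)$ and $\tilde w-\lambda e_0$ contain no positive powers, and hence do not depend on $\lambda$. The first is $\fk$-valued, by the parity condition in the definition of $\cA_r$. The second equals $\tilde m_{-1}e_0\in W_-$, and we write it as $\sum_i v_i^k\nu_i$. From $\langle\tilde w,\tilde w\rangle=-s^2=1-\lambda^2$ we get $|v^k|=1$. Equations \eqref{eq:lax} are now polynomial in $\lambda$, so they hold for all $\lambda$. This proves the claim, and the constant term of \eqref{eq:wplus} gives \eqref{eq:approx}.

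\medskip

Finally, suppose that $f_k''=-\frac{k^2}2\sin2f_k$. Then $f_k$ extends to $\R$, and $A^0=\lambda J(dx)+T\,df_k$ is flat on $\R^n$. Choose a regular $\tau$ with $\tau_j+\kappa\tau_l=2$, so that $J(\tau)=H+J(\tau^\perp)$. Put
$$
Y=e^{-f_kT}He^{f_kT},\qquad L=\lambda^3J(\tau)+2\lambda^2f_k'\,T-k^2\lambda\,Y .
$$
By \eqref{eq:su2} we have $Y'=f_k'[Y,T]$ and $[Y,H]=2\sin2f_k\;T$. Therefore
$$
[L,A^0]=-k^2\lambda\,\big[Y,\tfrac\lambda2H+f_k'T\big]\,du=\big(-k^2\lambda^2\sin2f_k\;T-k^2\lambda Y'\big)\,du=dL .
$$
After increasing $r$, Lemma \ref{lem:killing} gives a map $m^0$ for $A^0$ on a ball containing $\Omega'$. Since $Le_0=0$, the vector $m^0e_0$ is a multiple of $e_0$. As $m^0$ is orthogonal and equals $I$ at infinity, $m^0e_0=e_0$. By \eqref{eq:minus}, $\tilde m\,m^0$ is a wave function of $v^k$.
\end{proof}

For $0<\delta<\pi/4$, let $\phi_\delta$ be the motion of a pendulum:
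$$
\phi_\delta''=-\tfrac12\sin2\phi_\delta,\qquad\phi_\delta(0)=\delta,\qquad\phi_\delta'(0)=0 .
$$
It is periodic, $|\phi_\delta|\le\delta$, and $\sin2\phi_\delta$ has mean zero. We denote by $\eta(\delta)\in(0,1)$ the mean of $\cos2\phi_\delta$. As $\delta\to0$, the period tends to $2\pi$ and $\phi_\delta/\delta$ tends to the cosine. Hence
\begin{equation}\label{eq:eta}
1-\eta(\delta)^2=(2+o(1))\,\delta^2 .
\end{equation}

\begin{corollary}\label{cor:double}
Let $0<\delta<\pi/4$ and $\eta=\eta(\delta)$. Let $V(\eta x_1+x_2)$ be a travelling wave from Example \ref{ex:wave} with this value of $\eta$. Then for every $\varepsilon>0$ and every ball centred at $0$ there are, on this ball, a solution $v$ with a wave function and a function $\psi$ such that
$$
|\psi|\le2\delta,\qquad\big|\,v(x)-R_{23}(\psi(x))\,V\big(\eta(x_1+x_2)\big)\,\big|<\varepsilon .
$$
\end{corollary}

\begin{proof}
The functions $f_k(u)=\phi_\delta(ku)$ satisfy all assumptions of Theorem \ref{thm:corr} with $h=\eta$. The corresponding maps $M$ have norm at most $1$. By Corollary \ref{cor:seed} we can apply the theorem to the travelling wave, with $\alpha=\partial_2+\partial_3$, on a slightly larger ball. Fix $k$ so that the error is less than $\varepsilon/2$. The resulting solution has a wave function, so we can apply the theorem to it with $\alpha=\partial_2-\partial_3$, again with an error less than $\varepsilon/2$.

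The two rotation angles add up to a function $\psi$ with $|\psi|\le2\delta$. The composition of the two maps $M$ is $x\mapsto(x_1,\eta x_2,\eta x_3,x_4,\dots,x_n)$, which turns $\eta x_1+x_2$ into $\eta(x_1+x_2)$.
\end{proof}

\section{Large asymptotic polyhedra.}\label{sec:4}

\subsection{The volume of parallelepipeds.}

We can now prove the main result.

\begin{theorem}\label{thm:slab}
Let $n\ge3$, let $v^0\in S^{n-1}$ have positive entries, and let $0<\varepsilon<\min_jv_j^0$. There is $\rho\in(0,1]$ with the following property. For every $a>0$ there is an $n$-dimensional submanifold of curvature $-1$ in $\E^{2n-1}$ which contains an asymptotic parallelepiped $\Pi$ with edges $a,\dots,a,\rho$, and whose metric \eqref{eq:metric} satisfies $|v-v^0|<\varepsilon$. In particular,
\begin{equation}\label{eq:vol}
\operatorname{Vol}(\Pi)\ \ge\ \rho\,(2a)^{n-1}\prod_j(v_j^0-\varepsilon).
\end{equation}
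\end{theorem}

\begin{proof}
Put $\delta=\varepsilon/6$ and $\eta=\eta(\delta)$. Take the travelling wave of Example \ref{ex:wave} with $V(0)=v^0$. Choose $\rho\in(0,1]$ such that $|V(t)-v^0|<\varepsilon/3$ for $|t|\le3\rho$. None of these choices depends on $a$.

Let $\sigma^1=(1,-1,1,\dots,1)$ and $\sigma^n=(1,1,\dots,1)$. For $2\le j\le n-1$, let $\sigma^j$ be obtained from $\sigma^1$ by changing the sign of the entry with index $j+1$. These $n$ vectors have determinant $\pm2^{n-1}$. Define $\Pi$ by \eqref{eq:par} with edges $a,\dots,a,\rho$. On $\Pi$ we have $x_1+x_2=2t_n\in[0,2\rho]$.

Apply Corollary \ref{cor:double}, with error $\varepsilon/3$, on an open ball containing $\Pi$. Let $\Omega$ be the part of the ball where $|x_1+x_2|<3\rho$. It is a convex neighbourhood of $\Pi$, and on it
$$
|v-v^0|<\tfrac\varepsilon3+2\delta+\tfrac\varepsilon3=\varepsilon .
$$
So $v$ is positive on $\Omega$, and Lemma \ref{lem:imm} gives the submanifold. Its volume form is $v_1\cdots v_n\,dx$, and the Euclidean volume of $\Pi$ is $\rho(2a)^{n-1}$. This proves \eqref{eq:vol}.
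\end{proof}

Denote by $\mathcal V_n(a)$ the supremum of the volumes of asymptotic parallelepipeds with all edges at most $a$, taken over all $n$-dimensional submanifolds of curvature $-1$ in $\E^{2n-1}$. The formula of Hazzidakis gives $\mathcal V_2(a)\le2\pi$.

\begin{corollary}\label{cor:main}
For every $n\ge3$ there is $c_n>0$ such that
$$
c_n\,a^{n-1}\ \le\ \mathcal V_n(a)\ \le\ \frac{2n}{n-1}\,a^{n-1}\qquad\text{for all }a\ge1 .
$$
Moreover, the volume of an asymptotic parallelepiped is not bounded above by any locally bounded function of the angles between asymptotic lines at its vertices.
\end{corollary}

\begin{proof}
The lower bound is \eqref{eq:vol}. For the upper bound, note that a parallelepiped $\Pi$ is simply connected and so admits a local isometry into $\Hy^n$. Pulling back the gradient of a Busemann function, we get a unit vector field on $\Pi$ with divergence $n-1$. Hence $(n-1)\operatorname{Vol}(\Pi)\le\operatorname{Vol}(\partial\Pi)$. Each of the $2n$ facets is parametrized by a box with edges at most $a$ and has unit coordinate vectors, so its volume is at most $a^{n-1}$.

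The cosine of the angle between two asymptotic vectors $\sigma,\sigma'$ is $\sum_j\sigma_j\sigma_j'v_j^2$. By Theorem \ref{thm:slab}, there are parallelepipeds of arbitrarily large volume on which all these angles are arbitrarily close to their values for $v=v^0$. This gives the last statement.
\end{proof}

\begin{remark}
A bound on the extrinsic curvature does not restore the conjecture. Since $\sum v_j^2=1$, we always have $|\II|^2=\sum v_j^{-2}-n\ge n(n-1)$. Take $v^0=(1,\dots,1)/\sqrt n$ and small $\varepsilon$ in Theorem \ref{thm:slab}. Then $|\II|^2$ is as close to $n(n-1)$ as we wish, uniformly in $a$.
\end{remark}

\subsection{The boundary area of octahedra.}

The parallelepipeds above have one short edge. To obtain positive solutions on large balls, we apply Theorem \ref{thm:corr} a third time. The oscillation now has amplitude close to the largest one compatible with positivity, and $h$ is close to $0$.

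\begin{theorem}\label{thm:octa}
For every sufficiently large $a$ there is a three-dimensional submanifold of curvature $-1$ in $\E^5$ which contains the octahedron $P_a=\{|x_1|+|x_2|+|x_3|\le a\}$, in principal coordinates, and on which
$$
\operatorname{Area}(\partial P_a)\ \ge\ \frac a{5000}.
$$
\end{theorem}

\begin{proof}
Put $\delta=10^{-5}/a$ and $\eta=\eta(\delta)$. Throughout the proof $\delta$ is assumed small. Take the travelling wave of Example \ref{ex:wave} with
$$
n=3,\qquad \omega_3=1,\qquad c=1,\qquad \ell(0)=10\delta,\qquad p(0)=q(0)>0 .
$$
By \eqref{eq:eta}, $|c_1|$ and $|c_2|$ are at most $2\delta^{-2}$. Let $|t|\le\delta/250$. From \eqref{eq:euler} we get first $|\ell-10\delta|\le\delta$ and then $|p'|,|q'|\le22/\delta$. As $p(0)=q(0)$ is close to $1/\sqrt2$, we obtain
\begin{equation}\label{eq:pq}
9\delta\le\ell\le11\delta,\qquad 0.6\le p\le 0.8,\qquad 0.6\le q\le0.8\qquad\text{for }|t|\le\delta/250 .
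\end{equation}

Let $\hat v$ be the solution given by Corollary \ref{cor:double} on the ball $|x|<2a$, with error $\delta^2$. Put $u=x_1+x_2$. At points with $|u|\le\delta/250$, and with $p,q,\ell$ evaluated at $\eta u$, we have
$$
|\hat v_1-p|\le\delta^2,\qquad|\hat v_2-q|\le2\delta^2+22\delta^2+\delta^2,\qquad|\hat v_3-\ell|\le2\delta .
$$
Since $|p+\ii q|$ is close to $1$, at these points
\begin{equation}\label{eq:arg}
7\delta\le\hat v_3\le13\delta,\qquad|\hat v_1+\ii\hat v_2|\ge\tfrac12,\qquad\big|\arg(\hat v_1+\ii\hat v_2)-\arg(p+\ii q)\big|\le30\delta^2 .
\end{equation}

\medskip

Now put $h=200\delta^2$ and $\mu=50\delta^2$, so that $2ah=\delta/250$. For $|u|\le2a$, let $\theta(u)$ be the argument of $p+\ii q$ at $t=\eta hu$. By \eqref{eq:pq},
$$
h\sin2\theta\ \ge\ 2hpq\ \ge\ 144\,\delta^2\ >\ \sin2\mu .
$$
Hence $he^{2\ii\theta(u)}$ lies in the set $\{|z|\le1,\ \operatorname{Im}z\ge\sin2\mu\}$. This set is the convex hull of the arc $\{e^{2\ii\chi}\mid\mu\le\chi\le\frac\pi2-\mu\}$.

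It follows that there are smooth functions $\chi_k:[-2a,2a]\to[\mu,\frac\pi2-\mu]$ with $e^{2\ii\chi_k}\to he^{2\ii\theta}$ in the weak-$*$ topology. Indeed, divide the interval into $k$ equal parts. On each part take a step function $\chi$ with values in $[\mu,\frac\pi2-\mu]$ for which the mean of $e^{2\ii\chi}$ equals the value of $he^{2\ii\theta}$ at the midpoint. Then mollify, with an $L^1$ error less than $1/k$. The functions $f_k=\chi_k-\theta$ satisfy $e^{2\ii f_k}\to h$ in the weak-$*$ topology.

We apply Theorem \ref{thm:corr} to $\hat v$ with these $f_k$, with $\alpha=\partial_1+\partial_2$, and with $\Omega'=\{|x|<\sqrt2\,a\}$. For $x\in\Omega'$ we have $|u(Mx)|=h|u|\le\delta/250$, so \eqref{eq:arg} holds at $Mx$. Consider the vector $R_{12}(f_k(u))\,\hat v(Mx)$. Its third entry lies in $[7\delta,13\delta]$. Its first two entries form a complex number of modulus at least $\frac12$, whose argument differs from $\chi_k(u)$ by at most $30\delta^2$ and thus lies in $[20\delta^2,\frac\pi2-20\delta^2]$. All three entries therefore have a positive lower bound independent of $x$ and $k$. By \eqref{eq:approx}, for large $k$ the solution $v=v^k$ is positive on $\Omega'$ and satisfies $6\delta\le v_3\le14\delta$. Lemma \ref{lem:imm} gives a submanifold containing $P_a$.

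\medskip

On each of the eight faces of $P_a$ the area element is
$$
\sqrt{v_1^2v_2^2+v_3^2(v_1^2+v_2^2)}\;dx_1dx_2\ \ge\ v_3\sqrt{1-v_3^2}\;dx_1dx_2\ \ge\ 5\delta\,dx_1dx_2 .
$$
Each face projects onto a triangle of Euclidean area $a^2/2$. The total area is thus at least $20\,\delta a^2=a/5000$.
\end{proof}

\begin{remark}
For odd $n$, the argument announced in \cite{Mo25} bounds the volume of $\partial P_a$ by an averaged Gauss--Bonnet formula and then uses the isoperimetric inequality of $\Hy^n$. By Theorem \ref{thm:octa}, for $n=3$ a universal bound of this kind cannot follow from the geometry of the immersion in a neighbourhood of $P_a$. We make no claim about the even-dimensional part of \cite{Mo25}.
\end{remark}

\section{The mechanism, its sources, and what remains open.}\label{sec:5}

The construction rests on one observation. An oscillation in the plane of two principal directions compresses both of the corresponding coordinates, as far as the slowly varying part of the solution is concerned. On a surface this is only a homothety of the coordinate plane, which preserves the asymptotic directions. When a third coordinate is present and is left alone, the compression moves the asymptotic directions. A wave front transverse to all of them can then be turned into one that is spanned by them.

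\medskip

Three classical ideas enter the proofs. The first is the dressing method of Zakharov and Shabat \cite{ZS}; see \cite{TU} for its formulation through loop groups, and \cite{ABT,FP} for the soliton theory of space forms. Comparing two expressions for $\tilde F$, one without negative and one with few positive powers of $\lambda$ in its derivative, is the standard step of this method. The second is the diagonalization of a Lax operator at $\lambda=\infty$, as in Drinfeld and Sokolov \cite{DS}. In Lemma \ref{lem:killing} the diagonalizing series converges because of a polynomial Killing field. Such fields were used for immersions of space forms by Ferus and Pedit \cite{FP}.

The third is the corrugation of Nash and Kuiper \cite{Na,Ku}, in which a rapid oscillation realizes an average that is not available pointwise. Their corrugations leave an error, which is removed by iteration at the cost of smoothness. Here the single factorization \eqref{eq:factor} removes it. This is possible because the factorization only needs uniform convergence of the frames for bounded $\lambda$, although the derivatives of the $f_k$ are unbounded.

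\medskip

Our results do not answer the global question. Complete hyperbolic $n$-manifolds with nontrivial fundamental group do not immerse isometrically in $\E^{2n-1}$ \cite{Xa,Ni}. An immersion of $\Hy^n$ would have unbounded second fundamental form \cite{DOV}, whereas immersions into $\E^{2n}$ exist \cite{Gu}. A volume argument for $\Hy^n$ needs a bound only for one exhausting family of domains. The parallelepipeds of Theorem \ref{thm:slab} are thin, and Theorem \ref{thm:octa} concerns boundary area, so the following weaker statement is not excluded.

\begin{question}
Let $n\ge3$. Is there a constant $C_n$ such that, for every $a$ and every positive solution on the ball $|x|<2a$, the ball $|x|<a$ has volume at most $C_n$?
\end{question}

\end{document}
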